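\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[text={5.5in,8.5in},centering]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem*{main}{Main result}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Screening at the Larkin length]{Exponential screening of pinned elastic manifolds at the Larkin length}
\author{Claude}
\date{Autonomous unpublished manuscript}

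\begin{abstract}
We prove that an arbitrarily weak Gaussian pinning force makes the linear response of an elastic manifold in its ground state decay exponentially, in every dimension. In dimensions $d\le 3$ the decay length is at most a constant times the Larkin length, as predicted by the theory of collective pinning, and the exponent is shown to be optimal for $d=1,2$. As a consequence, confined ground states almost surely forget their boundary conditions at an exponential rate that does not depend on the confinement.
\end{abstract}

\maketitle

\section{Introduction}

We study the minimizers, or ground states, of the random elastic energy
\begin{equation}\label{eq:energy}
\cE(\varphi)=\frac12\sum_{\{x,y\}\cap\Lambda\ne\emptyset}(\varphi_x-\varphi_y)^2+\sum_{x\in\Lambda}\Big(\frac{m^2}{2}\varphi_x^2+F_x(\varphi_x)\Big),\qquad \varphi:\Z^d\to\R .
\end{equation}
Here $\Lambda\subset\Z^d$ is finite, the first sum is over nearest neighbor edges, $\varphi$ equals a given function $\tau$ outside $\Lambda$, $0\le m\le1$, and the $F_x$ are independent random potentials. This is the standard model of a domain wall or a charge density wave in a medium with impurities. When $d=1$ and $m=0$ it is also the action of a randomly kicked Hamilton-Jacobi equation, with $x$ in the role of time.

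The Hessian of $\cE$ at the ground state $\varphi$ and its inverse are
\begin{equation}\label{eq:hess}
H=-\Delta+m^2+\diag\big(F_x''(\varphi_x)\big),\qquad G=H^{-1},
\end{equation}
with Dirichlet conditions outside $\Lambda$. The entry $G(x,y)$ is the displacement at $y$ per unit of an infinitesimal force applied at $x$. Without disorder the range of $G$ is about $1/m$, which diverges as $m\to0$.

The theory of collective pinning, due to Larkin and Ovchinnikov \cite{La70,LO79} and to Fukuyama, Lee and Rice \cite{FL78,LR79}, predicts that any amount of disorder cuts off this range; see \cite{BFGLV94} for a survey. Let $\sigma$ be the standard deviation of $F_x''(0)$. The average curvature of the potential over a cube of side $\ell$ is of order $\sigma\ell^{-d/2}$. For $d<4$ it overtakes the elastic stiffness $\ell^{-2}$ at the \emph{Larkin length} $\sigma^{-2/(4-d)}$. For $d=4$ the predicted length is exponential in $\sigma^{-2}$, and for $d>4$ this heuristic gives no cutoff at weak disorder.

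Fyodorov and Le Doussal \cite{FLD20} computed the averaged Green function of the Hessian at the edge of its spectrum, by the replica method and in the limit where $\varphi_x$ has infinitely many components. They found exponential decay on the Larkin length. The rigorous results on the Larkin scale and on the Hessian that we know of \cite{BBM24,BK24,XZ22} concern the same limit. For finitely many components, Dembin, Elboim, Hadas and Peled \cite{DEHP24} proved bounds on the roughness of the ground state, and \cite{FLRT18} studies the mean number of critical points when $d=1$. The difficulty with \eqref{eq:hess} is that its potential is evaluated at the solution of a global, non-convex problem. Its values are strongly dependent and take both signs.

We prove the predicted screening for the scalar model \eqref{eq:energy} with Gaussian forces. Put
\begin{equation}\label{eq:larkin}
\ell_\sigma=1+\sigma^{-2/(4-d)}\quad(d\le3),\qquad \ell_\sigma=\exp\big((2d+1)^2/\sigma^2\big)\quad(d\ge4).
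\end{equation}

\begin{main}
There are $c=c(d)>0$ and $A=A(d,\sigma)$ such that, for all $\Lambda$, $m$ and $\tau$,
\[
\bE\,G(x,y)\le A\,e^{-c|x-y|/\ell_\sigma}.
\]
For every $m>0$ the finite volume ground states converge almost surely, at an exponential rate of at least $c/\ell_\sigma$. See Theorems~\ref{thm:screen} and~\ref{thm:conv}.
\end{main}

\begin{remark}
Theorem~\ref{thm:lower} shows that the rate of decay of $\bE G$ obtained here is optimal up to a constant for $d=1$, and up to a factor $\sqrt{\log(1/\sigma)}$ for $d=2$. For $d\ge3$ we do not prove optimality.
\end{remark}

No such decay is visible in the averaged ground state. By the statistical tilt symmetry \cite{SVBO88}, $\bE\varphi$ is exactly the ground state of the model without disorder. In the mean, the influence of the boundary therefore decays at a rate of at most $m$, and not at all if $m=0$. Our results say that this long range influence is carried by rare events.

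The proof has parallels with the work of Khanin and Zhang \cite{KZ17} and of Iturriaga, Khanin and Zhang \cite{IKZ17} on random Hamilton-Jacobi equations on the torus, which extends \cite{EKMS00}. That work has three parts, and our Step C adapts the third:
\begin{itemize}
\item A barrier function measures the cost of moving the minimizer at a single time. The randomness of the potential at that time makes its minimum non-degenerate.
\item Non-degeneracy of the barrier implies that the minimizer is hyperbolic.
\item An error of size $\delta$ is upgraded to $\delta^q$ with $q>1$, which turns slow convergence into convergence at the hyperbolic rate.
\end{itemize}
In our setting hyperbolicity means exponential decay of $G$. When the time variable ranges over $\Z^d$ there is no cocycle, and the theory of Lyapunov exponents is not available. We proceed as follows.
\begin{enumerate}
\item \emph{(Step A)} We compute the law of the forces seen from the ground state. The barrier at a site $y$ is monotone in the curvature $F_y''(\varphi_y)$, and this yields a one-sided integration by parts inequality.
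\item \emph{(Step B)} We apply this inequality to a nonlinear average of the response over a cube. It shows that the response contracts across every cube larger than the Larkin length.
\item \emph{(Step C)} We upgrade the convergence at rate $m$ to convergence at rate $c/\ell_\sigma$.
\end{enumerate}
The change of variables in Step A is of Kac-Rice type. Its determinant is the one in \cite{PS79,FLRT18}, here restricted to global minima. The use of fractional moments in Step B goes back to Aizenman and Molchanov \cite{AM93}.

The paper is organized as follows. Section~\ref{sec:stat} contains the assumptions and the theorems. Step A occupies Sections~\ref{sec:ground} and~\ref{sec:response}. In Section~\ref{sec:reduce} we deduce the decay of $G$ from a local estimate, Proposition~\ref{prop:local}, and Section~\ref{sec:upgrade} carries out Step C. The local estimate, which is Step B, is proved in Section~\ref{sec:larkin}. Section~\ref{sec:lower} proves the lower bound.

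\section{Statement of the main results}\label{sec:stat}

Write $F_x(u)=\int_0^uf_x(s)\,ds$. We assume the following throughout.
\begin{itemize}
\item[] \emph{Assumption 1.} The $f_x$, $x\in\Z^d$, are independent copies of a centered stationary Gaussian process $f$ on $\R$ with $C^2$ sample paths.
\item[] \emph{Assumption 2.} $\sigma^2:=\bE f'(0)^2>0$.
\end{itemize}
No decay is required of the covariance $\Gamma(u)=\bE f(0)f(u)$. Thus the three usual classes of disorder are all allowed: stationary potentials (random bond), forces whose covariance has positive integral (random field), and $f(u)=\xi_1\cos u+\xi_2\sin u$ with $\xi_1,\xi_2$ independent centered Gaussians of equal variance (charge density waves).

We write $|x|$ for the maximum norm and $\Lambda_L=\{x\in\Z^d:|x|\le L\}$. The letters $c,C$ denote positive constants that depend only on $d$. For fixed $\Lambda,m,\tau$ we shall see that, almost surely, the ground state is unique, $H$ is positive definite, and $G$ has non-negative entries. We set $G(x,y)=0$ unless $x,y\in\Lambda$.

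\begin{theorem}\label{thm:screen}There is $A=A(d,\sigma)$ such that the following hold for every finite $\Lambda\subset\Z^d$, every $m\in[0,1]$ and every $\tau$.
\begin{enumerate}
\item For all $x,y$,
\[
\bE\,G(x,y)\le A\,e^{-c|x-y|/\ell_\sigma},\qquad \bE\,G(x,y)^{1/2}\le C\ell_\sigma^{3/2}\,e^{-c|x-y|/\ell_\sigma}.
\]
\item If $\Lambda=\Lambda_L$ with $L\ge\ell_\sigma$, the susceptibility $\chi_x=\sum_yG(x,y)$ satisfies
\[
\frac1{|\Lambda|}\sum_{x\in\Lambda}\bE\,\chi_x^{1/2}\le C\ell_\sigma .
\]
\end{enumerate}
\end{theorem}

Item (2) says that the typical susceptibility is $O(\ell_\sigma^2)$, with no $\sigma$-dependent prefactor. The next theorem concerns the nonlinear problem.

\begin{theorem}\label{thm:conv}
Let $0<m\le1$. There are a random configuration $\varphi^\infty:\Z^d\to\R$ and an almost surely finite random variable $L_0$ with the following property. For all $L\ge L_0$, every ground state $\varphi$ in $\Lambda_L$ with boundary values $|\tau|\le L$ satisfies
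\[
\max_{|x|\le L/4}|\varphi_x-\varphi^\infty_x|\le e^{-cL/\ell_\sigma}.
\]
\end{theorem}

The boundary values may depend on the disorder. The rate does not depend on $m$, although $L_0$ does. In contrast, the ground states $\varphi^\pm$ with boundary values $\pm L$ satisfy $\bE(\varphi_0^+-\varphi_0^-)\ge2Le^{-m(L+1)}$; see the remark after Corollary~\ref{cor:mean}.

To state the lower bound, let
\[
w_\sigma=C_0\sigma^{4/3}\ \ (d=1),\qquad w_\sigma=C_0\sigma^2\log(2+1/\sigma)\ \ (d=2),\qquad w_\sigma=C_0\sigma^2\ \ (d\ge3),
\]
where $C_0=C_0(d)$ is large enough.

\begin{theorem}\label{thm:lower}
Let $G_L$ be the inverse Hessian for $\Lambda=\Lambda_L$. For every $z\in\Z^d$,
\[
\liminf_{L\to\infty}\frac1{|\Lambda_L|}\sum_{x\in\Lambda_L}\bE\,G_L(x,x+z)\ge(-\Delta_{\Z^d}+m^2+w_\sigma)^{-1}(0,z).
\]
\end{theorem}

\begin{corollary}\label{cor:rate}
Let $m=0$ and $\sigma\le1/2$. Let $\kappa(\sigma)$ be the supremum of all $\kappa$ such that $e^{\kappa|x-y|}\bE G(x,y)$ is bounded uniformly in $\Lambda,x,y$. Then $c/\ell_\sigma\le\kappa(\sigma)\le\sqrt{w_\sigma}$. In particular,
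\begin{align*}
c\sigma^{2/3}&\le\kappa(\sigma)\le C\sigma^{2/3}&&(d=1),\\
c\sigma&\le\kappa(\sigma)\le C\sigma\sqrt{\log(1/\sigma)}&&(d=2),\\
c\sigma^2&\le\kappa(\sigma)\le C\sigma&&(d=3).
\end{align*}
\end{corollary}

\section{Ground states and the barrier function}\label{sec:ground}

\subsection{Existence, uniqueness and order}
By Fernique's theorem the $C^2$ norm of $f$ on $[0,1]$ has all moments. By stationarity and the Borel-Cantelli lemma, there is an almost surely finite $X$ such that
\begin{equation}\label{eq:growth}
|f_x(u)|+|f_x''(u)|\le X(1+|x|+|u|)^{1/4},\qquad x\in\Z^d,\ u\in\R .
\end{equation}

Let $B=-\Delta+m^2$ act on $\R^\Lambda$ with Dirichlet conditions. It is positive definite, its diagonal entries are $2d+m^2$, and its entries on edges are $-1$. Let $g\in\R^\Lambda$ solve $(-\Delta+m^2)g=0$ in $\Lambda$ with boundary values $\tau$. Up to a constant, the energy is
\[
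\cE_g(\varphi)=\tfrac12\langle\varphi-g,B(\varphi-g)\rangle+\sum_{x\in\Lambda}F_x(\varphi_x),\qquad\varphi\in\R^\Lambda .
\]
We consider this function for every $g\in\R^\Lambda$. It has a minimizer by \eqref{eq:growth}, and every minimizer solves
\begin{equation}\label{eq:EL}
B(\varphi-g)+\mathbf f(\varphi)=0,\qquad\text{where }\mathbf f(\varphi)=(f_x(\varphi_x))_{x\in\Lambda}.
\end{equation}
We write $\mathbf f=(f_x)_{x\in\Lambda}$, and we call $T_s\mathbf f=(f_x(s_x+\cdot))_{x\in\Lambda}$ the forces seen from $s\in\R^\Lambda$. For non-random $s$, the families $T_s\mathbf f$ and $\mathbf f$ have the same law.

\begin{lemma}\label{lem:unique}
\begin{enumerate}
\item Almost surely, $\cE_g$ has a unique minimizer for Lebesgue almost every $g$.
\item For each $g$ the minimizer $\varphi$ is almost surely unique, and the law of $(\varphi-g,T_\varphi\mathbf f)$ does not depend on $g$.
\item Let $\varphi,\varphi'$ be ground states for boundary values $\tau\le\tau'$. If one of the two ground states is unique, then $\varphi\le\varphi'$.
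\end{enumerate}
\end{lemma}
\begin{proof}
The function $g\mapsto\min\cE_g-\frac12\langle g,Bg\rangle$ is finite and concave. For each minimizer $\varphi$ of $\cE_g$, the vector $-B\varphi$ is a supergradient at $g$. So the minimizer is unique at every point of differentiability, which gives (1).

The substitution $\varphi\mapsto\varphi-g$ turns $\cE_g$ into the energy $\cE_0$ with forces $T_g\mathbf f$, up to a constant. Hence the probability of uniqueness does not depend on $g$. It equals one by (1) and Fubini's theorem, and (2) follows.

For (3), we have $\cE(\varphi\wedge\varphi')+\cE(\varphi\vee\varphi')\le\cE(\varphi)+\cE(\varphi')$, by an edge by edge comparison in \eqref{eq:energy}. Thus $\varphi\wedge\varphi'$ is a ground state for $\tau$, and $\varphi\vee\varphi'$ is one for $\tau'$.
\end{proof}

\subsection{The forces seen from the ground state}
For a family of forces $\mathbf f$, define
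\[
W_x=f_x'(0),\qquad H=B+\diag(W),\qquad R_x(u)=\int_0^u\big(f_x(s)-f_x(0)\big)\,ds .
\]
For the family $T_\varphi\mathbf f$, this matrix $H$ is the Hessian \eqref{eq:hess}. The \emph{contact set} is
\[
\cC=\Big\{\mathbf f:\ \tfrac12\langle v,Bv\rangle+\sum_{x\in\Lambda}R_x(v_x)\ge0\ \text{ for all }v\in\R^\Lambda\Big\}.
\]
Expanding at $v=0$ shows that $H$ is positive semi-definite on $\cC$. We write $\bP_0$ and $\bE_0$ for the product Gaussian law of $\mathbf f$ and its expectation.

\begin{proposition}\label{prop:law}
If $\varphi$ is the ground state, then the law of $T_\varphi\mathbf f$ has density
\[
\rho=\frac{\det H}{\det B}\,\one_\cC
\]
with respect to $\bP_0$.
\end{proposition}
\begin{proof}
Let $\Psi(s)=s+B^{-1}\mathbf f(s)$. If $g=\Psi(s)$, then
\[
\cE_g(s+v)-\cE_g(s)=\tfrac12\langle v,Bv\rangle+\sum_x\int_0^{v_x}\big(f_x(s_x+t)-f_x(s_x)\big)\,dt .
\]
Together with \eqref{eq:EL}, this shows that $s$ minimizes $\cE_g$ if and only if $g=\Psi(s)$ and $T_s\mathbf f\in\cC$. Moreover,
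\[
|\det D\Psi(s)|\,\one_\cC(T_s\mathbf f)=\rho(T_s\mathbf f).
\]
Let $\Phi\ge0$ be a measurable function of the forces, let $q$ be a probability density on $\R^\Lambda$, and let $\varphi(g)$ be the minimizer of $\cE_g$. By Lemma~\ref{lem:unique}(1) and the area formula for the $C^1$ map $\Psi$, almost surely
\[
\int q(g)\,\Phi(T_{\varphi(g)}\mathbf f)\,dg=\int q\big(s+B^{-1}\mathbf f(s)\big)\,(\Phi\rho)(T_s\mathbf f)\,ds .
\]
Take expectations. By Lemma~\ref{lem:unique}(2), the left side becomes $\bE\,\Phi(T_\varphi\mathbf f)$. Since $T_s\mathbf f$ has the law of $\mathbf f$ for each $s$, the right side becomes
\[
\bE_0\Big[(\Phi\rho)(\mathbf f)\int q\big(s+B^{-1}\mathbf f(0)\big)\,ds\Big]=\bE_0[\Phi\rho].\qedhere
\]
\end{proof}

In particular, the Hessian at the ground state is almost surely positive definite. Its off-diagonal entries are non-positive, so $G$ has non-negative entries.

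\begin{corollary}\label{cor:mean}
The ground state satisfies $\bE\varphi=g$.
\end{corollary}
\begin{proof}
By \eqref{eq:EL} and Proposition~\ref{prop:law}, $\varphi-g$ is integrable. We may take $g=0$. The process $-f(-\,\cdot)$ has the same law as $f$, and this change of the forces replaces $\varphi$ by $-\varphi$.
\end{proof}

\begin{remark}
Let $\Lambda=\Lambda_L$ and $\tau=1$. Choose $\kappa\in[0,m]$ with $2(\cosh\kappa-1)=m^2$. Comparison with the solution $\cosh(\kappa x_1)/\cosh(\kappa(L+1))$ gives $g_0\ge e^{-m(L+1)}$. This proves the claim made after Theorem~\ref{thm:conv}.
\end{remark}

From now on, for any function $\Phi$ of $W$ we write $\bE\Phi=\bE_0[\rho\,\Phi]$. By Proposition~\ref{prop:law}, this is the expectation of $\Phi$ evaluated at the curvatures $f_x'(\varphi_x)$ of the ground state.

\subsection{The barrier at one site}
For $y\in\Lambda$, the \emph{barrier function} is
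\[
Q_y(u)=\inf\Big\{\tfrac12\langle v,Bv\rangle+\sum_xR_x(v_x):\ v_y=u\Big\}.
\]
For the forces seen from the ground state, $Q_y(u)$ is the least cost of moving $\varphi_y$ by $u$. Clearly $\cC=\{Q_y\ge0\}$.

Put $e(s)=-\Gamma'(s)/\sigma^2$. Since $\bE f(s)f'(0)=-\Gamma'(s)$, the process $\tilde f_y=f_y-W_ye$ is independent of $W_y$ under $\bP_0$. Let $\cF_y$ be the $\sigma$-algebra generated by $\tilde f_y$ and the $f_x$ with $x\ne y$. Under $\bP_0$, the variable $W_y$ is independent of $\cF_y$ and has the centered Gaussian density $p$ of variance $\sigma^2$.

\begin{lemma}\label{lem:barrier}
There is an $\cF_y$-measurable threshold $\theta_y\in[-2d-1,\infty]$ such that $\cC=\{W_y\ge\theta_y\}$. Moreover, $\bP_0$-almost surely on $\{\theta_y<\infty\}$,
\[
\det H=M_y(W_y-\theta_y^0),
\]
where $M_y>0$ and $\theta_y^0\le\theta_y$ are $\cF_y$-measurable. In particular, $H$ is positive definite for all values $W_y>\theta_y$.
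\end{lemma}
\begin{proof}
We have $e(0)=0$ and $\int_0^ue=(\Gamma(0)-\Gamma(u))/\sigma^2$. Therefore
\[
Q_y(u)=\widetilde Q_y(u)+W_y\,\frac{\Gamma(0)-\Gamma(u)}{\sigma^2},
\]
with $\widetilde Q_y$ measurable with respect to $\cF_y$. The coefficient of $W_y$ is non-negative. So the set of values of $W_y$ for which $Q_y\ge0$ is closed, and contains every number larger than one of its elements. On this set $H(y,y)=2d+m^2+W_y\ge0$. This gives the first claim.

The determinant is affine in $W_y$. Its slope $M_y$ is the principal minor obtained by deleting the site $y$. This is a non-zero polynomial in the variables $W_x$, $x\ne y$, so $M_y\ne0$ almost surely. Since $\det H\ge0$ for all $W_y\ge\theta_y$, we get $M_y>0$ and $\theta_y^0\le\theta_y$.
\end{proof}

\section{Properties of the linear response}\label{sec:response}

Fix $h\in\R^\Lambda$ with $h\ge0$, and let $u=Gh\ge0$ be the response to the force $h$. We extend $u$ by zero outside $\Lambda$. Writing $\partial_y=\partial/\partial W_y$, we have for $y,z\in\Lambda$
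\begin{equation}\label{eq:u}
W_yu_y=\Delta u_y-m^2u_y+h_y,\qquad \partial_yu_z=-G(z,y)u_y\le0 .
\end{equation}

By Cramer's rule, $N_y:=u_y\det H/\det B$ is a polynomial in $W$. It \emph{does not depend on $W_y$}, because it is a determinant in which column $y$ of $H$ has been replaced by $h$. By Lemma~\ref{lem:barrier}, $N_y\ge0$ on $\{\theta_y<\infty\}$. Also, for any function $k$ of $W$ that is non-negative or polynomially bounded,
\begin{equation}\label{eq:section}
\bE[u_yk]=\bE_0\Big[N_y\int_{\theta_y}^\infty k\,p(w)\,dw\Big],
\end{equation}
where $w$ is the value given to $W_y$. All expectations of $u_y$ against polynomials in $W$ are thus finite. Let
\[
\mu=\frac{\int_{-2d-1}^\infty wp(w)\,dw}{\int_{-2d-1}^\infty p(w)\,dw}\ \ge\ \frac{\sigma}{\sqrt{2\pi}}\,e^{-(2d+1)^2/(2\sigma^2)}.
\]

\begin{lemma}\label{lem:ibp}
Let $y\in\Lambda$.
\begin{enumerate}
\item $\bE[u_yW_y]\ge\mu\,\bE u_y$.
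\item Let $k\ge0$ be a bounded $C^1$ function on $\{W:H\text{ is positive definite}\}$, with $\partial_yk\ge0$. Then
\[
\bE[k\,u_yW_y]\ge\sigma^2\,\bE[u_y\,\partial_yk].
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The mean of $p$ conditioned on $[\theta,\infty)$ increases with $\theta$, and $\theta_y\ge-2d-1$. So (1) follows from \eqref{eq:section}. For (2), we use $wp=-\sigma^2p'$ to get, for $\theta_y<\infty$,
\[
\int_{\theta_y}^\infty k\,wp\,dw=\sigma^2k(\theta_y+)\,p(\theta_y)+\sigma^2\int_{\theta_y}^\infty(\partial_yk)\,p\,dw .
\]
The boundary term is non-negative. Multiply by $N_y$ and apply \eqref{eq:section}.
\end{proof}

The first inequality already produces a positive mass in every dimension.

\begin{proposition}\label{prop:mass}
For all $x,y\in\Lambda$,
\begin{equation}\label{eq:mass}
\bE\,G(x,y)\le\frac1\mu\Big(\frac{2d}{2d+\mu}\Big)^{|x-y|},\qquad\bE\chi_x\le\frac1\mu .
\end{equation}
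Moreover, $\bE\,G(x,y)^{3/2}\le A_1$ for some $A_1=A_1(d,\sigma)$.
\end{proposition}
\begin{proof}
Taking expectations in \eqref{eq:u} and using Lemma~\ref{lem:ibp}(1), we find $(B+\mu)\bE u\le h$. The matrix $(B+\mu)^{-1}$ has non-negative entries, so $\bE u\le(B+\mu)^{-1}h$. Expand this inverse in powers of the adjacency matrix of $\Lambda$. The choices $h=\delta_x$ and $h=1$ give \eqref{eq:mass}.

Since $G(x,y)^2\le G(x,x)G(y,y)$, it suffices to prove the last claim for $x=y$. Take $h=\delta_y$. By Lemma~\ref{lem:barrier}, on $\{W_y>\theta_y\}$ we have
\[
u_y=G(y,y)=(W_y-\theta_y^0)^{-1}\le(W_y-\theta_y)^{-1}.
\]
For any real $\theta$,
\[
\int_\theta^\infty\frac{p(w)\,dw}{\sqrt{w-\theta}}\le\int_\theta^\infty p+2\sup_{w\ge\theta}p(w)\le(1+4p(0))\int_\theta^\infty p+\frac2{\sigma^2}\int_\theta^\infty wp .
\]
In the second inequality, the supremum equals $p(\theta)=\sigma^{-2}\int_\theta^\infty wp$ if $\theta\ge0$, and it equals $p(0)\le2p(0)\int_\theta^\infty p$ if $\theta<0$. Now \eqref{eq:section} gives
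\[
\bE u_y^{3/2}\le(1+4p(0))\,\bE u_y+2\sigma^{-2}\,\bE[u_yW_y].
\]
Finally $\bE u_y\le1/\mu$, and $\bE[u_yW_y]\le1+2d/\mu$ by \eqref{eq:u} and \eqref{eq:mass}.
\end{proof}

\section{Reducing to a local estimate}\label{sec:reduce}

For weak disorder $\mu$ is exponentially small. To reach the Larkin length in $d\le3$, we have to use the collective effect of all the sites in a cube.

Let $\ell\ge3$ be an integer. For $j\in\Z^d$ let $\Box_j=\ell j+\{0,\dots,\ell-1\}^d$, and let $\Box_j^+$ be the union of the $3^d$ cubes $\Box_i$ with $|i-j|\le1$. For $u=Gh$ as above, define
\[
U_j=\Big(\ell^{-d}\sum_{z\in\Box_j}u_z^3\Big)^{1/3},\qquad\eta_j=\ell^2\max_{\Box_j^+}h,
\]
where $h=0$ outside $\Lambda$. Each $U_j$ is integrable, and all but finitely many vanish.

\begin{proposition}\label{prop:local}
For every $h\ge0$ and every $j$,
\[
\bE U_j^{1/2}\le\Big(\frac{C}{\sigma^2\ell^{4-d}}\Big)^{1/12}\Big(\eta_j^{1/2}+\sum_{|i-j|\le1}\bE U_i^{1/2}\Big).
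\]
\end{proposition}

The proof is given in Section~\ref{sec:larkin}. We now derive the first theorem from it.

\begin{proof}[Proof of Theorem~\ref{thm:screen}]
Suppose first that $d\ge4$. Since $e^t\ge\sqrt{2t}$ for $t\ge0$, we have $\sigma\ell_\sigma^{1/2}\ge1$. Hence $\mu\ge c\sigma\ell_\sigma^{-1/2}\ge c/\ell_\sigma$. All the claims follow from \eqref{eq:mass} and Jensen's inequality.

Let $d\le3$, and take $\ell=\lceil K\ell_\sigma\rceil$ with $K\ge3$. Then $\sigma^2\ell^{4-d}\ge K$. We fix $K=K(d)$ so large that Proposition~\ref{prop:local} gives
\begin{equation}\label{eq:contract}
\bE U_j^{1/2}\le\tfrac12\eta_j^{1/2}+\tfrac12\max_{|i-j|\le1}\bE U_i^{1/2}.
\end{equation}
If $0\le h\le1$, then $\eta_j\le\ell^2$. Taking the maximum over $j$, we obtain
\begin{equation}\label{eq:apriori}
\max_j\bE U_j^{1/2}\le\ell .
\end{equation}

For $h=1$ we have $u=\chi$ and $\sum_{x\in\Box_j}u_x^{1/2}\le\ell^dU_j^{1/2}$. If $L\ge\ell_\sigma$, at most $C|\Lambda_L|\ell^{-d}$ cubes meet $\Lambda_L$. This proves (2).

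Next let $h=\delta_x$, with $x\in\Box_{j_0}$. Then $\eta_j=0$ for $|j-j_0|\ge2$. By \eqref{eq:contract}, the numbers $S_n=\max_{|j-j_0|\ge n}\bE U_j^{1/2}$ satisfy $S_n\le S_{n-1}/2$ for $n\ge2$. With \eqref{eq:apriori} this gives $S_n\le2^{1-n}\ell$ for all $n\ge0$. If $y\in\Box_j$, then $G(x,y)\le\ell^{d/3}U_j\le\ell U_j$ and $|j-j_0|\ge|x-y|/\ell-1$. Therefore
\[
\bE\,G(x,y)^{1/2}\le4\,\ell^{3/2}\,2^{-|x-y|/\ell},
\]
which is the second bound in (1). The first bound follows, with a smaller $c$, from Proposition~\ref{prop:mass} and
\[
\bE\,G(x,y)\le\big(\bE\,G(x,y)^{1/2}\big)^{1/2}\big(\bE\,G(x,y)^{3/2}\big)^{1/2}.\qedhere
\]
\end{proof}

\section{Convergence of ground states: localization and upgrade}\label{sec:upgrade}

In this section $0<m\le1$ is fixed, and $\lambda=c/\ell_\sigma$ is the rate in Theorem~\ref{thm:screen}(1). Let $\varphi^\pm$ be the ground states in $\Lambda_L$ with boundary values $\pm L$. Almost surely they are unique for all $L$. Put $D=\varphi^+-\varphi^-$, and let $H$ and $G$ be the Hessian at $\varphi^-$ and its inverse. We first record what follows from the confinement and from the linear theory.

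\begin{lemma}\label{lem:localize}
There is $\gamma=\gamma(d,m)>0$ such that almost surely, for all large $L$:
\begin{enumerate}
\item Every ground state in $\Lambda_L$ or $\Lambda_{L+1}$ with $|\tau|\le L$ satisfies $|\varphi|\le L$. Also $|f_x''(u)|\le L$ for $x\in\Lambda_L$ and $|u|\le L$.
\item Every ground state in $\Lambda_L$ with $|\tau|\le L$ lies between $\varphi^-$ and $\varphi^+$. Moreover $0\le D_x\le e^{-\gamma L}$ for $|x|\le L/2$.
\item $G(x,y)\le L^{2d+2}e^{-\lambda|x-y|}$ for all $x,y\in\Lambda_L$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose $M=\max|\varphi|>L$. The maximum is attained at a site $x$ of the box. At this site the equation $-\Delta\varphi_x+m^2\varphi_x+f_x(\varphi_x)=0$ and \eqref{eq:growth} give
\[
m^2M\le|f_x(\varphi_x)|\le X(4M)^{1/4}.
\]
This is impossible for large $L$. The bound on $f_x''$ also follows from \eqref{eq:growth}, which proves (1).

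The ordering in (2) is Lemma~\ref{lem:unique}(3). By Corollary~\ref{cor:mean}, $\bE D$ solves $(-\Delta+m^2)\bE D=0$ with boundary values $2L$. Hence
\[
\bE D_x\le2L\Big(\frac{2d}{2d+m^2}\Big)^{L-|x|}.
\]
For small $\gamma$, the bound in (2) follows from Markov's inequality and the Borel-Cantelli lemma. Item (3) follows in the same way from Theorem~\ref{thm:screen}(1), since it fails with probability at most $CAL^{-2}$.
\end{proof}

The rate $\gamma$ tends to zero with $m$. It is only used to enter the regime in which an error of size $\delta$ generates errors of size $\delta^2$.

\begin{lemma}\label{lem:upgrade}
Almost surely, for all large $L$, we have $D_x\le e^{-\lambda L/5}$ for $|x|\le L/4$.
\end{lemma}
\begin{proof}
Regard $D$ as a vector in $\R^{\Lambda_L}$. Subtracting the equations for $\varphi^+$ and $\varphi^-$, we get
\[
(HD)_y=2Ln_y-\big[f_y(\varphi_y^+)-f_y(\varphi_y^-)-f_y'(\varphi_y^-)D_y\big],
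\]
where $n_y$ is the number of neighbors of $y$ outside $\Lambda_L$. By Lemma~\ref{lem:localize}(1), the bracket has absolute value at most $LD_y^2/2\le2L^3$. So for large $L$ we have $(HD)_y\le3L^3$ everywhere, and $(HD)_y\le LD_y^2$ for $|y|\le L/2$. Since $G$ has non-negative entries, Lemma~\ref{lem:localize}(3) gives
\begin{equation}\label{eq:upgrade}
D_x\le3L^{2d+5}\sum_{y\in\Lambda_L}e^{-\lambda|x-y|}\big(\one_{|y|>L/2}+D_y^2\,\one_{|y|\le L/2}\big).
\end{equation}

Let $r(x)=\max(L/2-|x|,0)$ and $\|D\|=\max_{x\in\Lambda_L}e^{\lambda r(x)}D_x$. We have $r(x)-|x-y|\le r(y)$, and $r(y)=0$ for $|y|>L/2$. By \eqref{eq:upgrade} and Lemma~\ref{lem:localize}(2), for large $L$,
\[
\|D\|\le L^{3d+6}\big(1+e^{-\gamma L}\|D\|\big).
\]
Hence $\|D\|\le2L^{3d+6}$ for large $L$. The lemma follows because $r(x)\ge L/4$ when $|x|\le L/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conv}]
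By Lemmas~\ref{lem:localize}(2) and~\ref{lem:upgrade}, for large $L$ any two ground states in $\Lambda_L$ with boundary values bounded by $L$ differ by at most $e^{-\lambda L/5}$ on $\{|x|\le L/4\}$.

Let $\varphi^L$ be the ground state in $\Lambda_L$ with $\tau=0$. The configuration $\varphi^{L+1}$ is a ground state in $\Lambda_L$ for its own boundary values, and these are bounded by $L$ by Lemma~\ref{lem:localize}(1). So $|\varphi_x^{L+1}-\varphi_x^L|\le e^{-\lambda L/5}$ for $|x|\le L/4$. Therefore $\varphi^L$ converges pointwise to a limit $\varphi^\infty$. Summing the geometric series proves the theorem, with the rate $\lambda/6$.
\end{proof}

\section{Estimates at the Larkin scale}\label{sec:larkin}

It remains to prove Proposition~\ref{prop:local}. Fix $j$, and write $\Box=\Box_j$, $\Box^+=\Box_j^+$ and $U=U_j$. For $\epsilon>\eta_j$, let
\[
Z=\Big(\epsilon^3+\ell^{-d}\sum_{z\in\Box^+}u_z^3\Big)^{1/3}.
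\]
By H\"older's inequality and the definition of $\eta_j$,
\begin{equation}\label{eq:norms}
\sum_{\Box^+}u\le C\ell^dZ,\qquad\sum_{\Box^+}u^2\le C\ell^dZ^2,\qquad\max_{\Box^+}h\le\ell^{-2}Z .
\end{equation}

Fix a smooth function $\alpha:\R^d\to[0,1]$ that equals $1$ on $[0,1]^d$ and is supported in $[-\frac12,\frac32]^d$. Put $a_y=\alpha(y/\ell-j)$. Then $a=1$ on $\Box$. Since $\ell\ge3$, the support of $a$ and all its neighbors lie in $\Box^+$. Also $|\Delta a|\le C\ell^{-2}$, and $|a_y-a_z|\le C/\ell$ for neighbors $y,z$.

\subsection{Two deterministic bounds}
The next lemma holds whenever $H$ is positive definite. It involves no bound on the size of $W$.

\begin{lemma}\label{lem:det}
We have
\begin{align}
\sum_{y\in\Lambda}a_yu_yW_y&\le C\ell^{d-2}Z,\label{eq:upper}\\
\sum_{y,z\in\Box}u_y^2\,G(y,z)\,u_z^2&\ge c\,\ell^{d+2}\,U^6Z^{-2}.\label{eq:lowerG}
\end{align}
\end{lemma}
\begin{proof}
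For $y\notin\Lambda$ we have $\Delta u_y\ge0$. So \eqref{eq:u} and summation by parts give
\[
\sum_{y\in\Lambda}a_yu_yW_y\le\sum_{y\in\Z^d}a_y(\Delta u_y+h_y)=\sum_{y\in\Z^d}\big(u_y\Delta a_y+a_yh_y\big).
\]
Now \eqref{eq:upper} follows from \eqref{eq:norms}.

For \eqref{eq:lowerG} we use $au$ as a test function. By the symmetry of $H$,
\[
\langle au,H(au)\rangle-\langle a^2u,Hu\rangle=-\tfrac12\sum_{y,z}H(y,z)\,u_yu_z(a_y-a_z)^2 .
\]
The diagonal terms vanish, and $Hu=h$. Hence, by \eqref{eq:norms},
\[
\langle au,H(au)\rangle=\sum_{\text{edges }\{y,z\}}u_yu_z(a_y-a_z)^2+\sum_ya_y^2u_yh_y\le C\ell^{d-2}Z^2 .
\]
Let $v=u^2\one_\Box$. Then $\langle v,au\rangle=\ell^dU^3$. The Cauchy-Schwarz inequality
\[
\langle v,au\rangle^2\le\langle v,Gv\rangle\,\langle au,H(au)\rangle
\]
gives \eqref{eq:lowerG}.
\end{proof}

\subsection{Contraction across a cube}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
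Let $k=Z^{-1/2}$, so that $0<k\le\epsilon^{-1/2}$. By \eqref{eq:u},
\[
\partial_yk=\tfrac12\,Z^{-7/2}\,\ell^{-d}\,u_y\sum_{z\in\Box^+}u_z^2\,G(z,y)\ge0 .
\]
Thus Lemma~\ref{lem:ibp}(2) applies at every $y\in\Lambda$. Multiply by $a_y$ and sum over $y$:
\[
\bE\Big[Z^{-1/2}\sum_{y\in\Lambda}a_yu_yW_y\Big]\ge\frac{\sigma^2}{2\ell^d}\,\bE\Big[Z^{-7/2}\sum_{y\in\Lambda}\sum_{z\in\Box^+}a_yu_y^2\,G(y,z)\,u_z^2\Big].
\]
All the terms on the right are non-negative, so we may keep only those with $y,z\in\Box$. Using \eqref{eq:upper} on the left and \eqref{eq:lowerG} on the right, we arrive at
\[
C\ell^{d-2}\,\bE Z^{1/2}\ge c\,\sigma^2\ell^2\,\bE\big[Z^{1/2}(U/Z)^6\big].
\]
This compares the elastic term $\ell^{d-2}$ with the disorder term $\sigma^2\ell^2$, and the two balance at the Larkin length. By H\"older's inequality,
\begin{align*}
\bE U^{1/2}=\bE\big[Z^{1/2}(U/Z)^{1/2}\big]
&\le\Big(\bE\big[Z^{1/2}(U/Z)^6\big]\Big)^{1/12}\big(\bE Z^{1/2}\big)^{11/12}\\
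&\le\Big(\frac{C}{\sigma^2\ell^{4-d}}\Big)^{1/12}\bE Z^{1/2}.
\end{align*}
Finally, $Z^3=\epsilon^3+\sum_{|i-j|\le1}U_i^3$, and therefore $Z^{1/2}\le\epsilon^{1/2}+\sum_{|i-j|\le1}U_i^{1/2}$. Let $\epsilon$ decrease to $\eta_j$.
\end{proof}

\section{Estimates from relative entropy}\label{sec:lower}

To bound $G$ from below, we bound the mean curvature at the ground state from above. Let $\bar w=|\Lambda|^{-1}\sum_{x\in\Lambda}\bE W_x$.

\begin{lemma}\label{lem:entropy}
We have $\bE W_x\ge0$ for all $x\in\Lambda$, and $\bar w\le w_\sigma$.
\end{lemma}
\begin{proof}
By Proposition~\ref{prop:law} and Lemma~\ref{lem:barrier}, the conditional density of $W_x$ given $\cF_x$ is proportional to $(w-\theta_x^0)\one_{w\ge\theta_x}p(w)$. This is $p$ times a non-decreasing function, so its mean is non-negative.

The relative entropy of $\rho\,d\bP_0$ with respect to $\bP_0$ is
\[
I=\bE\log\det H-\log\det B,
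\]
which is finite since $\rho$ is bounded by a polynomial in $W$. For every real $t$, the entropy inequality gives
\[
I\ge t\sum_x\bE W_x-\log\bE_0e^{t\sum_xW_x}=|\Lambda|\big(t\bar w-t^2\sigma^2/2\big).
\]
Hence $I\ge|\Lambda|\bar w^2/(2\sigma^2)$.

For an upper bound, let $b(t)=(-\Delta_{\Z^d}+t)^{-1}(0,0)$ for $t>0$. The function $b$ is decreasing, and $(B+t)^{-1}(x,x)\le b(t)$. By the concavity of $\log\det$,
\[
\log\det H\le\log\det(B+t)+\sum_x(B+t)^{-1}(x,x)\,(W_x-t).
\]
Also $\log\det(B+t)-\log\det B=\int_0^t\tr(B+s)^{-1}ds$. Since $\bE W_x\ge0$, it follows that
\[
I\le|\Lambda|\Big(\int_0^tb(s)\,ds+b(t)\,\bar w\Big).
\]
We may assume $\bar w>0$ and take $t=\bar w$. The two bounds on $I$ then give
\[
\bar w^2\le4\sigma^2\int_0^{\bar w}b(s)\,ds .
\]
From the Fourier representation, $b(s)\le Cs^{-1/2}$ for $d=1$, $b(s)\le C\log(2+1/s)$ for $d=2$, and $b(s)\le C$ for $d\ge3$. We get, respectively,
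\[
\bar w\le C\sigma^{4/3},\qquad\bar w\le C\sigma^2\log(2+1/\bar w),\qquad\bar w\le C\sigma^2 .
\]
In the second case, either $\bar w\le\sigma^2$ or $\log(2+1/\bar w)\le2\log(2+1/\sigma)$. So $\bar w\le w_\sigma$ in all cases, if $C_0$ is large enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $Y$ be the continuous time random walk with generator $\Delta$ started at $0$, and let $\mathbf E$ be its expectation. For a path on $[0,t]$, let $\Lambda^\circ$ be the set of $x$ such that $x+Y_s\in\Lambda_L$ for all $s\le t$. Since $H$ is positive definite, the Feynman-Kac formula gives
\[
\sum_xG_L(x,x+z)=\int_0^\infty e^{-m^2t}\,\mathbf E\Big[\one_{Y_t=z}\sum_{x\in\Lambda^\circ}\exp\Big(-\int_0^tW_{x+Y_s}\,ds\Big)\Big]dt .
\]
Fix $t$ and the path. Apply Jensen's inequality to the disorder and to the uniform average over $x\in\Lambda^\circ$. By Lemma~\ref{lem:entropy},
\[
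\frac1{|\Lambda^\circ|}\sum_{x\in\Lambda^\circ}\bE\exp\Big(-\int_0^tW_{x+Y_s}\,ds\Big)\ge\exp\Big(-t\,w_\sigma\frac{|\Lambda_L|}{|\Lambda^\circ|}\Big).
\]
As $L\to\infty$ we have $|\Lambda^\circ|/|\Lambda_L|\to1$. By Fatou's lemma, the lower limit in the theorem is at least
\[
\int_0^\infty e^{-(m^2+w_\sigma)t}\,\mathbf E[\one_{Y_t=z}]\,dt=(-\Delta_{\Z^d}+m^2+w_\sigma)^{-1}(0,z).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rate}]
The lower bound on $\kappa(\sigma)$ is Theorem~\ref{thm:screen}. Suppose that $\bE G(x,y)\le A'e^{-\kappa|x-y|}$ for all $\Lambda,x,y$, with $\kappa>0$. By Theorem~\ref{thm:lower},
\[
(-\Delta_{\Z^d}+w_\sigma)^{-1}(0,z)\le A'e^{-\kappa|z|}.
\]
Sum over the hyperplane $z_1=n\ge1$. The left side becomes the one-dimensional Green function, a positive multiple of $e^{-\kappa_0n}$ with $2(\cosh\kappa_0-1)=w_\sigma$. The right side is $O(n^{d-1}e^{-\kappa n})$. Hence $\kappa\le\kappa_0\le\sqrt{w_\sigma}$.
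\end{proof}

\end{document}
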